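\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage,cite}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\qed}{\hspace*{\fill}$\Box$}
\newenvironment{proof}{\noindent{\bf Proof. }}{\qed\medskip}
\newenvironment{proofof}[1]{\medskip\noindent{\bf Proof of #1. }}{\qed\medskip}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{\Large Directed $k$-Stroll and Minimum-Norm Latency Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{directed $k$-stroll problem}, the input is an asymmetric metric, two nodes $s$ and $t$, and an integer $k$. We seek a shortest $s$-$t$ walk through at least $k$ distinct nodes. The best known approximation ratio, due to Bateni and Chuzhoy \cite{BC}, is polylogarithmic. We give a deterministic polynomial-time algorithm with a constant ratio.

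This follows from a more general result. Given numbers $T_1\le\dots\le T_k$, suppose that some $s$-$t$ walk of length at most $T_k$ reaches its $i$-th distinct node by time $T_i$, for every $i$. We find a walk that meets all these bounds up to one constant factor. As a second consequence, we compute a polynomial-size list of Hamiltonian paths that contains, for every monotone symmetric norm, a path whose vector of latencies is within a constant factor of optimal in that norm.
\end{abstract}

\section{Introduction}

Let $V$ be a set of $n$ nodes with nonnegative integer distances $d(u,v)$. We assume $d(v,v)=0$ and the triangle inequality, but not symmetry. In the \emph{directed $k$-stroll problem} we are also given $s,t\in V$ and $k\le n$, and must find a shortest $s$-$t$ walk containing at least $k$ distinct nodes. The case $k=n$ is the asymmetric traveling salesman path problem (ATSPP). The case $s=t$ is the \emph{directed $k$-tour problem}, and the two restrictions together give the asymmetric traveling salesman problem (ATSP). We use the word \emph{tour} for any closed walk.

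In the \emph{minimum-norm latency problem}, we seek a Hamiltonian path starting at $s$. The latency of a node is its distance from $s$ along the path, and the objective is a monotone symmetric norm of the vector of latencies. The $\ell_1$ norm gives the directed latency problem, and the $\ell_\infty$ norm gives ATSPP with a free endpoint.

We treat the two problems together. Given $0\le T_1\le\dots\le T_k$, call an $s$-$t$ walk \emph{$c$-paced} if its length is at most $cT_k$ and, for each $i\le k$, it has a prefix of length at most $cT_i$ with $i$ distinct nodes. The bounds say how many nodes must have been visited by a given time, but not which ones.

\subsection{Related work}

In symmetric metrics, $k$-stroll has a $(2+\epsilon)$-approximation \cite{CGRT}. It is the main subroutine in algorithms for orienteering, where the length is bounded and the number of nodes is maximized \cite{Blum,CKP}. An approximation for orienteering may give up a constant fraction of the nodes, whereas an approximation for $k$-stroll may give up none.

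The first polynomial-time results for directed $k$-stroll did give up nodes. The algorithm of Chekuri, Korula and P\'al \cite{CKP} visits $\Omega(k/\log^2k)$ nodes with three times the optimal length. Nagarajan and Ravi \cite{NR} obtained related results from a linear program. Bateni and Chuzhoy \cite{BC} gave the first true approximation for directed $k$-stroll, with a polylogarithmic ratio, and an $O(\log^2n/\log\log n)$-approximation for directed $k$-tour. Later progress on ATSP improves these ratios but leaves them at least logarithmic.

Svensson, Tarnawski and V\'egh \cite{STV} found the first constant-factor approximation for ATSP, and the constant was reduced in \cite{TV,Vygen,HY}. Feige and Singh \cite{FS} reduced ATSPP to ATSP with a constant loss, and Li \cite{Li} recently reported an arbitrarily small loss. The Feige--Singh reduction merges several $s$-$t$ paths, using the fact that all their nodes lie on the optimal path. This fact is not available when $k<n$.

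For directed latency, Friggstad, Salavatipour and Svitkina \cite{FSS} gave an $O(\log n)$-approximation. A constant ratio was obtained in quasi-polynomial time by Friggstad and Swamy \cite{FSw} and in polynomial time by Blauth and Mousavi \cite{BM}. In symmetric metrics, a single path is a constant-factor approximation for all norms at once \cite{GGKT,FTT}. We know of no constant ratio for general norms in asymmetric metrics.

\subsection{Our results}

All our algorithms are deterministic and run in polynomial time. Our main result determines the approximability of directed $k$-stroll up to a constant.

\begin{theorem}\label{thm:stroll}
There is an $O(1)$-approximation algorithm for the directed $k$-stroll problem.
\end{theorem}

\begin{theorem}\label{thm:norm}
Given an asymmetric metric and a node $s$, one can compute a list of Hamiltonian paths from $s$ that contains an $O(1)$-approximate solution to the minimum-norm latency problem for every monotone symmetric norm. The constant does not depend on the norm.
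\end{theorem}

One path would not suffice in Theorem \ref{thm:norm}. Take a node $b$ and a set $A$ of $L^2$ nodes at distance zero from each other. Let $d(s,A)=1$, $d(s,b)=L$ and $d(b,A)=0$, and let all other distances be $L^2$. Visiting $b$ first loses a factor $\Omega(L)$ in $\ell_1$, and any other order loses a factor $\Omega(L)$ in $\ell_\infty$.

Both theorems are derived in Section \ref{sec:apps} from the following reduction, which we prove in Section \ref{sec:red}.

\begin{theorem}\label{thm:red}
Suppose that directed $k$-tour has an $\alpha$-approximation algorithm. Then one can find a $(576\alpha+7)$-paced walk whenever a $1$-paced walk exists.
\end{theorem}

The published algorithms for $k$-tour do not give a constant $\alpha$, so Sections \ref{sec:round} and \ref{sec:tour} supply a proof of this ingredient.

\begin{theorem}\label{thm:tour}
The hypothesis of Theorem \ref{thm:red} holds with $\alpha=10^6$.
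\end{theorem}

We have not tried to optimize constants.

Our starting point is the method of \cite{FSS}. It uses splitting-off to pass to smaller and smaller sets of nodes, and separates the resulting flows into an acyclic part and a circulation. The acyclic part fixes the order of the path. The circulation is spliced in afterwards at carefully chosen representatives. We use this separation twice, both times to confine all losses to the cyclic part. In Section \ref{sec:red} we apply it to the optimal walk, and a dynamic program certifies that the cyclic pieces never count a node twice. In Section \ref{sec:round} we apply it to each connectivity level of a fractional solution, and the costs of the cyclic parts telescope.

Other ideas are also borrowed. Decomposing an optimal path and reassembling it by dynamic programming goes back to Blum et al.\ \cite{Blum} and is used for directed graphs in \cite{CKP,BC}. Grouping nodes by connectivity appears in \cite{NR}, where only one group is kept. Our use of laminar dual solutions follows \cite{STV,KTV,TV}.

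\section{Reduction from paced walks to tours}\label{sec:red}

If one can return cheaply from the end of a stretch of the optimal walk to its start, then the stretch can be replaced by an approximate $k$-tour. The difficulty is that tours found for different stretches may choose the same nodes. We therefore restrict each tour to a region, and check that the regions whose counts are added together are disjoint.

\subsection{Stations and plans}

We add auxiliary points called \emph{gates}. For distinct $u,w\in V$, the gate $[u,w]$ has an arc of length $0$ from $u$ and an arc of length $d(u,w)$ to $w$. The \emph{dead-end} gate $[u,\cdot]$ has only the arc from $u$. The \emph{site} of these gates is $u$. The start gate has site $s$, and its only arc goes to $s$ and has length $0$. We extend $d$ by shortest paths, allowing the value $\infty$. Distances within $V$ do not change.

A \emph{station} $a$ consists of a gate, a \emph{rank} $\rk(a)\in\{0,\dots,k\}$, and a \emph{time} $\tau(a)\le 6T_k$ from the set $\Gamma=\{0\}\cup\{(1+1/n)^j:j=0,1,\dots\}$. There are polynomially many stations. The station $o$ has the start gate, rank $0$ and time $0$. Distances to and from a station refer to its gate. We write $\ell(a,b)=\tau(b)-\tau(a)$.

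A sequence of stations is a \emph{chain} if $d(a,b)\le\ell(a,b)$ for consecutive $a,b$, and hence whenever $a$ precedes $b$. A chain is \emph{$\gamma$-separated} if $d(b,a)\ge\gamma\,\ell(a,b)$ whenever $a$ precedes $b$. The \emph{region} of a pair of stations is
\[
R(a,b)=\{v\in V:\ d(v,a)>3\,d(a,v)\ \text{ and }\ d(b,v)>3\,d(v,b)\}.
\]

\begin{lemma}\label{lem:disjoint}
In a $1$-separated chain, the regions of the consecutive pairs are disjoint.
\end{lemma}
\begin{proof}
Suppose that $v\in R(a,b)\cap R(a',b')$, where $b$ precedes or equals $a'$. Let $x=d(v,b)$, $y=d(a',v)$ and $L=\ell(b,a')$, all of which are finite. Then $3x<d(b,v)\le L+y$ and $3y<d(v,a')\le x+L$. Adding these gives $d(a',b)\le x+y<L$, a contradiction.
\end{proof}

Consider stations $a,b$ with $\rk(a)<\rk(b)$.
\begin{itemize}
\item The pair $(a,b)$ is a \emph{move} if the distance from the site of $a$ to the site of $b$ is at most $\ell(a,b)$, and $\tau(b)\le6T_{\rk(a)+1}$.
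\item The pair $(a,b)$ is a \emph{link} if $d(a,b)\le\ell(a,b)$ and the following test succeeds. Run the $k$-tour algorithm on $R(a,b)$ together with the site of $b$, asking for a tour through this site with $\rk(b)-\rk(a)$ nodes of $R(a,b)$. The tour returned must have length at most $48\alpha\,\ell(a,b)$. We store it with the link.
\end{itemize}

A \emph{plan} is a sequence of stations $o=a_0,a_1,\dots,a_m$ whose consecutive pairs are moves, together with a partition of $a_1,\dots,a_m$ into intervals called \emph{runs}. Each run $a_g,\dots,a_h$ must satisfy two conditions:
\begin{enumerate}
\item[(P1)] $\tau(a_g)\ge2\tau(a_{g-1})$.
\item[(P2)] It has a \emph{base} $\pi$, which is $o$ or a station of an earlier run, such that $\pi,a_g,\dots,a_h$ is a $3$-separated chain whose consecutive pairs are links.
\end{enumerate}
The \emph{parent} of a station of the run is its predecessor in this chain. A plan is \emph{complete} if $a_m$ has rank $k$ and the distance from its site to $t$ is at most $T_k$.

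Informally, a new run forgets the nodes collected since its base and is allowed to count them again. Condition (P1) makes the repeated work affordable.

\begin{lemma}\label{lem:sound}
A complete plan yields a $(576\alpha+7)$-paced walk.
\end{lemma}
\begin{proof}
Start at $s$. In step $j=1,\dots,m$, go to the site of $a_j$ and follow the tour stored with the link from its parent. Finally go to $t$.

Let $b$ be the parent of $a_j$. If $a_j$ begins a run, then $\ell(b,a_j)\le\tau(a_j)\le2\ell(a_{j-1},a_j)$ by (P1). Otherwise $b=a_{j-1}$. So step $j$ has length at most $(96\alpha+1)\ell(a_{j-1},a_j)$, and the first $j$ steps have total length at most
\[
(96\alpha+1)\,\tau(a_j)\le(576\alpha+6)\,T_{\rk(a_{j-1})+1}.
\]
It remains to show that these steps visit at least $\rk(a_j)$ distinct nodes.

We claim that the chain from $o$ to $a_j$ given by the parent relation is $1$-separated. Let $a$ precede $b$ on it, and let $\pi$ be the base of the run of $b$. If $a$ is $\pi$ or belongs to that run, then (P2) applies. Otherwise $a$ precedes $\pi$. Times do not decrease along a plan, so (P1) gives $\ell(a,\pi)\le\tau(\pi)\le\ell(\pi,b)$. Hence
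\[
d(b,a)\ge d(b,\pi)-d(a,\pi)\ge3\ell(\pi,b)-\ell(a,\pi)\ge\ell(a,b).
\]
By Lemma \ref{lem:disjoint}, the links of this chain have disjoint regions. Their tours have all been followed by the end of step $j$, and their targets sum to $\rk(a_j)$.
\end{proof}

\subsection{Decomposing the optimal walk}

\begin{lemma}\label{lem:tree}
If a $1$-paced walk exists, then there is an ordered tree of stations, with preorder $o=a_0,\dots,a_m$, such that:
\begin{enumerate}
\item[(a)] each pair $(a_{j-1},a_j)$ is a move, $a_m$ has rank $k$, and the distance from its site to $t$ is at most $T_k$;
\item[(b)] if $j\ge1$ and $a_j$ is not a first child, then $\tau(a_j)\ge2\tau(a_{j-1})$;
\item[(c)] each parent-child pair is a link, and each downward path is $23$-separated.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p_1=s,p_2,\dots,p_k$ be the first $k$ distinct nodes of the walk, so $d(p_k,t)\le T_k$. Set $\tau_0=\tau_1=0$, and let $\tau_{i+1}$ be the least element of $\Gamma$ that is at least $\tau_i+d(p_i,p_{i+1})$. Each rounding loses a factor of at most $1+1/n$, so $\tau_i\le3T_i$.

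Call an interval $[g,h]$ with $1\le g<h\le k$ \emph{reversible} if $d(p_h,p_g)\le23(\tau_h-\tau_g)$. For $0\le j\le z\le k$, call $j$ a \emph{$z$-cut} if no reversible interval has $g\le j<h\le z$. Both $0$ and $z$ are $z$-cuts, and a $z$-cut $j$ is also a $z'$-cut for $j\le z'\le z$.

The tree is produced by $\textsc{Build}(o,k)$. In each call $\textsc{Build}(a,z)$, the station $a$ is the one created most recently, and its rank is a $z$-cut. The call repeats the following steps until $\rk(a)=z$.
\begin{enumerate}
\item Let $j=\rk(a)$, and let $j'$ be the next $z$-cut after $j$.
\item If $2\tau_{j+1}<\tau_{j'}$, call $\textsc{Build}(a,z')$, where $z'$ is the largest index with $2\tau_{z'}<\tau_{j'}$. Note that $j<z'<j'$.
\item Create a station $b$ of rank $j'$ and time $\tau_{j'}$. Its gate is $[p_{j'},p_{j'+1}]$ if $j'<z$, and $[p_{j'},\cdot]$ otherwise. Make $b$ the last child of $a$, and set $a\leftarrow b$.
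\end{enumerate}
Stations are created in preorder. If step 2 makes no call, then $b$ is a first child, it follows $a$, and $\tau_{j'}\le2\tau_{j+1}\le6T_{j+1}$. Otherwise $b$ follows a station of rank $z'$, and $2\tau_{z'}<\tau_{j'}\le2\tau_{z'+1}\le6T_{z'+1}$. This proves (a) and (b).

Next we show that $(a,b)$ is a link. The gate of $a$ is the start gate or $[p_j,p_{j+1}]$, so $d(a,b)\le\ell(a,b)$. Let $j<i\le j'$. Since $j$ is a $z$-cut, $d(p_i,a)$ is either infinite or equal to $d(p_i,p_j)>23(\tau_i-\tau_j)\ge3d(a,p_i)$. Since $j'$ is a $z$-cut, $d(b,p_i)$ is either infinite or at least $d(p_{j'+1},p_i)>23(\tau_{j'}-\tau_i)\ge3d(p_i,b)$. Thus $p_{j+1},\dots,p_{j'}\in R(a,b)$.

No index strictly between $j$ and $j'$ is a $z$-cut. So the arcs of the path $p_{j+1},\dots,p_{j'}$ are covered by reversible intervals inside $[j+1,j']$. In a minimal such cover, each arc lies in at most two intervals. We can return from $p_{j'}$ to $p_{j+1}$ by jumping back over each interval in turn and walking forward along the overlaps. This costs at most $(2\cdot23+1)\ell(a,b)$. So there is a tour on $p_{j+1},\dots,p_{j'}$ of length at most $48\ell(a,b)$, and the test succeeds.

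Finally, let $c$ be a proper ancestor of $b$, of rank $i$. If $c=o$ or $b$ has a dead-end gate, then $d(b,c)=\infty$. Otherwise $j'+1\le z$. The station $c$ was created in the current call or an enclosing one, so $i$ is a $z$-cut. Hence $d(b,c)\ge d(p_{j'+1},p_i)\ge23\,\ell(c,b)$.
\end{proof}

\subsection{Finding a plan}

Separation is a condition on all pairs in a chain, so a dynamic program cannot check it directly. The slack between $23$ and $3$ makes up for this.

\begin{lemma}\label{lem:chain}
Let $H$ be an acyclic digraph whose vertices are labeled by stations, so that the labels on every path form a chain. In polynomial time one can compute a collection of $3$-separated paths that includes an $a$-$b$ path whenever $H$ has a $23$-separated $a$-$b$ path.
\end{lemma}
\begin{proof}
Call an $a$-$b$ path \emph{good} if it is $3$-separated and each vertex $c$ on it satisfies $d(c,a)\ge11\ell(a,c)$ and $d(b,c)\ge11\ell(c,b)$. One-vertex paths are good. Suppose we have a good $a$-$p$ path, an arc $pq$, and a good $q$-$b$ path, such that
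\begin{equation}\label{eq:rule}
a,p,q,b\ \text{ is $23$-separated}\qquad\text{and}\qquad\tau(p)\le\frac{\tau(a)+\tau(b)}2\le\tau(q).
\end{equation}
We claim that their concatenation is good. Let $c$ lie on the first path and $c'$ on the second. Since $\ell(q,c')\le\ell(a,q)$,
\[
d(c',a)\ge d(q,a)-d(q,c')\ge23\ell(a,q)-\ell(q,c')\ge11\ell(a,c').
\]
Symmetrically, $d(b,c)\ge11\ell(c,b)$. One of the pairs $(c,p)$, $(p,q)$, $(q,c')$, say $(e,e')$, has $\ell(e,e')\ge\ell(c,c')/3$. For this pair,
\[
11\ell(e,e')\le d(e',e)\le\ell(e',c')+d(c',c)+\ell(c,e)=d(c',c)+\ell(c,c')-\ell(e,e').
\]
So $d(c',c)\ge12\ell(e,e')-\ell(c,c')\ge3\ell(c,c')$, proving the claim.

Start with the one-vertex paths and apply this rule as long as it connects a new ordered pair, storing one path per pair. A nontrivial $23$-separated path has an arc $pq$ satisfying (\ref{eq:rule}), and the subpaths before and after that arc are $23$-separated. By induction on the number of arcs, a path is stored for its endpoints.
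\end{proof}

A \emph{fragment from $y$ to $z$ based at $\pi$} is defined like a plan with at least one run, except that it starts at the station $y$, ends at the station $z$, and $\pi$ replaces $o$ as a permitted base. Algorithm \ref{alg:plan} stores at most one such fragment $F(\pi,y,z)$ for each triple. In a vertex $(a,e)$ of its graph, $a$ advances along the first run, while $e$ retreats from $z$ over the fragments that will follow this run.

\begin{algorithm}[ht]
\caption{~Paced Walk}\label{alg:plan}
\begin{algorithmic}[1]
\State Compute all moves and links
\For{each triple $(\pi,y,z)$ of stations, in nonincreasing order of $\rk(y)$}
\State Let $H$ have a vertex $(a,e)$, labeled $a$, for each pair of stations, and the arcs
\Statex \qquad\quad (A) $(\pi,e)\to(b,e)$ if $(\pi,b)$ is a link, $(y,b)$ is a move, and $\tau(b)\ge2\tau(y)$
\Statex \qquad\quad (B) $(a,e)\to(b,e)$ if $a\ne\pi$ and $(a,b)$ is both a link and a move
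\Statex \qquad\quad (C) $(a,e)\to(a,e')$ if $\rk(e')>\rk(y)$ and $F(a,e',e)$ is stored
\If{Lemma \ref{lem:chain} gives a path from $(\pi,z)$ to some $(a,a)$ with $a\neq\pi$}
\State Let $\pi,b_1,\dots,b_h$ be the distinct labels on the path, in order
\State Set $F(\pi,y,z)$ to $y,b_1,\dots,b_h$, followed by the fragments of the (C) arcs, last arc first
\EndIf
\EndFor
\State {\bf return} the walk of a stored $F(o,o,z)$ that is a complete plan, if there is one
\end{algorithmic}
\end{algorithm}

\begin{proofof}{Theorem \ref{thm:red}}
The graph $H$ is acyclic because $\rk(a)-\rk(e)$ increases along every arc. Each stored sequence is a fragment. Indeed, $b_1,\dots,b_h$ is a run with base $\pi$. The appended fragments lead consecutively from $b_h$ to $z$, and each is based at one of $\pi,b_1,\dots,b_h$. Ranks increase along a fragment, so it has at most $k+1$ stations, and the running time is polynomial.

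Now take the tree of Lemma \ref{lem:tree}. Let $a_g\ne o$ be a station that is not a first child, with parent $\pi$, and let $z$ be the last station of its subtree. We show by downward induction on $g$ that $F(\pi,a_{g-1},z)$ is stored. Follow first children from $a_g$ to a leaf $a_h$. In preorder, the rest of the subtree of $a_g$ consists of the subtrees of the other children of $a_{h-1},a_{h-2},\dots,a_g$, in this order. By induction, a fragment is stored for each of them.

In $H$, go from $(\pi,z)$ to $(a_g,z)$ by an arc (A), which exists by Lemma \ref{lem:tree}. Use arcs (C) to retreat over the subtrees of the children of $a_g$, from the last child to the second. Then advance to $a_{g+1}$ by an arc (B), and continue in the same way. This path ends at $(a_h,a_h)$ and is $23$-separated, so Lemma \ref{lem:chain} finds a path and a fragment is stored.

The same argument applies to the triple $(o,o,a_m)$. We first retreat over the subtrees of the later children of $o$. We then take the arc (A) to $a_1$, which exists because $\tau(o)=0$. So a complete plan is stored, and Lemma \ref{lem:sound} finishes the proof.
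\end{proofof}

\section{Rounding an Eulerian digraph to tours}\label{sec:round}

For a walk, multigraph or flow $x$, let $d(x)$ be its total cost. We write $\delta^-(S)$ and $\delta^+(S)$ for the arcs entering and leaving $S$, and $\delta(S)$ for their union. This section proves an approximate analogue, for tours, of the arborescence packing theorem of \cite{BFJ}.

\begin{theorem}\label{thm:round}
Let $G$ be an Eulerian directed multigraph on $V$, given as a list of arcs. Let $r\in V$, and let $N$ be a positive integer. For $v\ne r$, let $\lambda_v$ be the minimum of $N$ and the arc-connectivity from $r$ to $v$. One can compute a distribution on tours through $r$ that has expected length at most $200\,d(G)/N$ and visits each $v\neq r$ with probability at least $\lambda_v/(256N)$.
\end{theorem}

We use two known results.

\begin{theorem}[Frank \cite{Frank}, Jackson \cite{Jackson}]\label{thm:split}
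In an Eulerian directed multigraph with no loop at $v$, each arc $vw$ can be paired with an arc $uv$ so that replacing both by $uw$ preserves all arc-connectivities between nodes other than $v$.
\end{theorem}

\begin{theorem}[Vygen \cite{Vygen}, Carr and Vempala \cite{CV}]\label{thm:atsp}
Let $\rho=15$, and let $x$ be a circulation in a digraph with $x(\delta^-(S))\ge1$ for every nonempty proper subset $S$ of the nodes. For any nonnegative arc costs, one can find a tour through all nodes that costs at most $\rho$ times the cost of $x$. Consequently, one can find a convex combination of such tours that uses each arc $e$ at most $\rho x_e$ times on average.
\end{theorem}

The earlier constants of \cite{STV,TV} would serve equally well, apart from the numerical bounds.

\subsection{Splitting off by levels}

Discard the nodes with $\lambda_v=0$, take $16$ copies of each arc, and multiply $N$ by $16$. The \emph{level} of $v\ne r$ is the integer $i\ge2$ with $4^i\le\lambda_v<4^{i+1}$. The level of $r$ is one more than the highest other level. For a tour $Z$ starting at $r$, let $Z_i$ be its shortcut to the visits of level at least $i$.

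\begin{lemma}\label{lem:euler}
One can find an Euler tour $Z$ of $G$ such that, for every $i$, the tour $Z_i$ enters each nonempty set $S\not\ni r$ of level-$i$ nodes at least $4^i$ times.
\end{lemma}
\begin{proof}
Remove the nodes other than $r$ in nondecreasing order of level, using Theorem \ref{thm:split}. Suitable pairs can be found by maximum flow computations. Each new arc remembers the walk that it replaces. When $v$ is removed, the walks of its loops are inserted into one of the pairs split at $v$. Such a pair exists because $v$ is still connected to $r$. In the end only loops at $r$ remain, and $Z$ is the concatenation of their walks. The arcs of $Z_i$ are exactly those present after all levels below $i$ were removed. In that graph, each level-$i$ node still has connectivity at least $4^i$ from $r$.
\end{proof}

Let $\Delta_i=d(Z_i)-d(Z_{i+1})$. These numbers are nonnegative and sum to $d(G)$. We will spend only $O(\Delta_i)$ on the cycles of level $i$.

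\subsection{Constructing the cycles of one level}

Fix a nonempty level $i$ below that of $r$. Let $U$ be its set of nodes, $q=4^i$ and $\Delta=\Delta_i$. Cut $Z_i$ at the visits of level above $i$, and call the pieces \emph{segments}. For $S\subseteq U$, let $\mu(S)$ be the number of segments that meet $S$. This can be far below $q$, since one segment may enter $S$ many times. We show that in this case $\Delta$ pays for cycles that join $S$ to other nodes.

Let $f(S)=q-4\mu(S)$, and let $g$ be an optimal solution of the following LP on the complete digraph on $U$:
\begin{align}
\min~~&d(g)\label{lp:level}\\
\text{s.t.}~~&g(\delta^+(v))=g(\delta^-(v))&&\forall v\in U\notag\\
&g(\delta(S))\ge2f(S)&&\forall\,\emptyset\ne S\subseteq U\notag\\
&g\ge0.\notag
\end{align}
The LP is feasible because $\mu(U)\ge q$. It can be solved in polynomial time, since $\mu$ is submodular and so separation is submodular minimization.

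The dual has potentials $\phi_v$ and variables $z_S\ge0$. Put $\tilde d(u,v)=d(u,v)+\phi_u-\phi_v$ and $\sigma(e)=\sum_{S:e\in\delta(S)}z_S$. The dual maximizes $2\sum_Sf(S)z_S$ subject to $\sigma(e)\le\tilde d(e)$ for all arcs. An arc is \emph{tight} if equality holds. For the analysis, choose an optimal dual solution that minimizes $\sum_Sz_S|S|$. Let $\cL$ be the support of $z$, and write $z(X)=\sum_{S\subseteq X}z_S$.

Two sets \emph{cross} if they intersect and neither contains the other. We use the standard fact that each arc lies in at most as many of $\delta(S\setminus S'),\delta(S'\setminus S)$ as of $\delta(S),\delta(S')$, and refer to it as \emph{posimodularity}.

\begin{claim}\label{cl:dual}
The family $\cL$ is laminar. Each $S\in\cL$ has $\mu(S)<q/4$ and is strongly connected by tight arcs inside $S$.
\end{claim}
\begin{proof}
In each case below, we decrease $\sum_Sz_S|S|$ while keeping the solution feasible and optimal. Note that $f$ does not decrease when we pass to a subset.

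If $f(S)\le0$, set $z_S$ to zero. If $S,S'\in\cL$ cross, move a small amount $\eta$ from their variables to those of $S\setminus S'$ and $S'\setminus S$. Finally, suppose that $S$ is partitioned into nonempty sets $A,B$ with no tight arc from $B$ to $A$. Move $\eta$ from $z_S$ to $z_A$, and decrease $\phi$ by $\eta$ on $B$. Arcs from $B$ to $A$ lose $2\eta$ of slack, and no other arc loses any.
\end{proof}

\begin{claim}\label{cl:nice}
Let $X\subseteq U$ be strongly connected by tight arcs and cross no member of $\cL$. For any $u,v\in X$ there is a tight $u$-$v$ path in $X$ on which the nodes of each $S\in\cL$ are consecutive. In particular, $\tilde d(u,v)\le2z(X)$.
\end{claim}
\begin{proof}
Use induction on $|X|$. Contract the maximal members of $\cL$ properly contained in $X$, take a simple tight path, and expand the contracted sets by induction. The path has at most two arcs in $\delta(S)$ for each $S\in\cL$ inside $X$, and none for the other members. The bound follows because $\tilde d$ satisfies the triangle inequality.
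\end{proof}

\begin{lemma}\label{lem:excess}
We have $q\,z(U)\le\Delta$, and hence $d(g)\le2\Delta$.
\end{lemma}
\begin{proof}
The \emph{excess} of a walk is its length minus the distance from its first node to its last. The excesses of the segments sum to $\Delta$. Consider a segment that meets $U$, and obtain $P$ by deleting its two end visits. Then $P$ is a walk in $U$, and its excess is at most that of the segment.

Partition $U$ into \emph{parts}, namely the maximal members of $\cL$ and the remaining singletons. We construct a path $Q$ with the same ends as $P$. From the current node, go to the last visit of $P$ to the current part, using Claim \ref{cl:nice}. Then follow the next arc of $P$, and repeat. The nodes of each $S\in\cL$ are consecutive on $Q$, so $\sigma(Q)\le2\sum_Xz(X)$, summed over the parts $X$ that $P$ meets. Every arc of $Q$ that is not tight is an arc of $P$. Therefore the excess of $P$ is at least
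\[
d(P)-d(Q)=\tilde d(P)-\tilde d(Q)\ge\sigma(P)-\sigma(Q).
\]

We sum this over the segments. By Lemma \ref{lem:euler}, they have at least $2q$ arcs in $\delta(S)$ for each $S\in\cL$. At most $2\mu(S)\le q/2$ of these are first or last arcs of a segment. So $\sum\sigma(P)\ge\frac32q\,z(U)$. Each part in $\cL$ is met by fewer than $q/4$ segments, so $\sum\sigma(Q)\le\frac12q\,z(U)$. This proves the first inequality. By duality, $d(g)=2\sum_Sf(S)z_S\le2q\,z(U)$.
\end{proof}

Call a nonempty set $S\subseteq U$ \emph{weak} if $g(\delta^-(S))<q/2$. The set $U$ is weak. Choose a maximal collection of disjoint, inclusion-minimal weak sets, and call them \emph{cores}. They can be found greedily, since minimum cut computations decide whether a given set has a weak subset. No weak set avoids all the cores.

\begin{lemma}\label{lem:core}
Each core $M$ has $\mu(M)\ge q/8$. One can find a tour $C_M$ on the nodes of each core so that $\sum_Md(C_M)\le12\rho\Delta/q$.
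\end{lemma}
\begin{proof}
The first statement follows from $q-4\mu(M)\le g(\delta^-(M))<q/2$.

By complementary slackness, arcs in the support of $g$ are tight, and $g(\delta(S))=2f(S)$ for $S\in\cL$. If a nonempty $A\subsetneq M$ received no flow from $M\setminus A$, it would be weak. So $M$ is strongly connected by tight arcs. If $M$ crossed some $S\in\cL$, we would have $g(\delta(M\setminus S))\ge q>g(\delta(M))$ and $g(\delta(S\setminus M))\ge2f(S)=g(\delta(S))$, contradicting posimodularity. Thus Claim \ref{cl:nice} applies to $M$.

Let $g[M]$ be the restriction of $g$ to the arcs inside $M$. We complete it to a circulation $g_M$ on $M$ by adding less than $q/2$ units of flow on direct arcs, from the nodes where $g$ leaves $M$ to those where it enters. Then $d(g_M)=\tilde d(g_M)\le\tilde d(g[M])+q\,z(M)$. As $\tilde d\ge0$ and the cores are disjoint,
\[
\sum_Md(g_M)\le d(g)+q\,z(U)\le3\Delta.
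\]
For a partition of $M$ into nonempty sets $A,B$, the flow of $g$ between them, in both directions together, is $g(\delta^-(A))+g(\delta^-(B))-g(\delta^-(M))>q/2$. So $g_M$ sends at least $q/4$ in each direction. Hence the subtour LP for ATSP on $M$ has value at most $4d(g_M)/q$, and we apply Theorem \ref{thm:atsp} to its optimal solution.
\end{proof}

\subsection{Finding representatives}

We next place each node on many tours that contain a node of higher priority, which will serve as the representative of the tour. The basic operation is a form of loop erasure.

\begin{lemma}\label{lem:erase}
Let $W$ be a tour, written as a sequence with equal first and last nodes, and let $A$ be a set of nodes that meets $W$. Suppose that between any two occurrences of the same node $v\notin A$ there is a node of $A$. Then $W$ can be split into tours of total length $d(W)$, each meeting $A$, such that a node $v\notin A$ with $m$ occurrences lies on at least $m/2$ of them.
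\end{lemma}
\begin{proof}
Write $W=Q_0Q_1\cdots Q_h$ with $h\ge1$, where consecutive pieces are joined at nodes of $A$ and no piece repeats a node outside $A$. Trivial pieces are allowed. If $h=1$, output $W$. Otherwise we reduce $h$ as follows.

If $Q_0$ and $Q_1$ share no node outside $A$, merge them. If they do, let $v$ be the first such node on $Q_0$. Output the tour that follows $Q_0$ from $v$ and then $Q_1$ up to $v$. It contains the node of $A$ that joins the two pieces. What remains of them forms a single piece that repeats no node outside $A$.

Each output tour removes at most two occurrences of any node outside $A$, and only of nodes that lie on it.
\end{proof}

\begin{lemma}\label{lem:noncore}
For each level $i$, one can find weighted tours of total weighted length at most $2\rho\Delta_i$, each containing a core node of level $i$, such that every non-core node of level $i$ lies on tours of total weight at least $4^i/4$.
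\end{lemma}
\begin{proof}
Let $A$ be the union of the cores, and assume $A\ne U$. After contracting $A$ to a single node, $2g/q$ satisfies the hypothesis of Theorem \ref{thm:atsp}. Scale the resulting convex combination by $q/2$ and cut its tours at $A$. This gives weighted walks with ends in $A$ and interior in $U\setminus A$. Their sum is at most $\rho g$, and each node of $U\setminus A$ lies on weight at least $q/2$.

The unused part of $\rho g$ is balanced at every node of $U\setminus A$. Decompose it into further walks of this kind and cycles avoiding $A$, and discard the cycles. Regard each walk as a weighted arc between its ends. Since $\rho g$ is a circulation, these arcs form a circulation on $A$, which we decompose into cycles. Shortcut repeated interior nodes in each walk, expand each cycle into its walks, and apply Lemma \ref{lem:erase}. The total weighted length is at most $\rho\,d(g)\le2\rho\Delta_i$.
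\end{proof}

Core nodes need representatives of a higher level. Applying Lemma \ref{lem:erase} to each level separately would cost a factor equal to the number of levels. The next lemma handles all levels at once.

\begin{lemma}\label{lem:ranked}
Let $Y$ be a tour from $r$ in which some visits to nodes other than $r$ are marked. Suppose that between any two marked visits to the same node there is a visit of higher level. One can find tours of total length at most $7d(Y)$ such that a node with $m$ marked visits lies on at least $m/2$ tours that contain a node of higher level.
\end{lemma}
\begin{proof}
View $Y$ as a sequence of positions. A \emph{$j$-stretch} is a maximal interval of positions of level at most $j$. Initially the marked positions are \emph{live}. We perform one round for each level $j$, in increasing order. After round $j$, the live positions in any $j$-stretch will carry distinct nodes.

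In round $j$, repeat the following in each $j$-stretch as long as possible. Take the leftmost live position $a$ whose node occurs at a later live position $b$ of the stretch. By hypothesis, this node has level below $j$. Record the interval $I=[a,b]$. Let $W_I$ be the tour through those positions of $I$ that are live or have level $j$, in order. Then kill the live positions of $I$ of level below $j$. The next interval starts after $b$, so the intervals of one round are disjoint.

Two live visits to the same node in $I$ lie in different $(j-1)$-stretches. So Lemma \ref{lem:erase} applies to $W_I$, with $A$ the set of level-$j$ nodes, and we output the resulting tours. After the last round, the live positions carry distinct nodes, and we output one tour from $r$ through all of them. Every marked visit is either killed in exactly one interval or survives, which gives the required count. It remains to prove that $\sum_Id(W_I)\le6d(Y)$.

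Let $I$ be recorded in round $j$. A position of level $i$ lies in no interval of a round before $i$. If it is live in round $j$, it also lies in no interval of a round strictly between $i$ and $j$. Therefore:
\begin{quote}
$(*)$ Each position used by $W_I$ lies in at most one interval of an earlier round.
\end{quote}
The interval $I$ has a position of level $j$, so no earlier interval contains it. An earlier interval that crosses $I$ contains an endpoint of $I$, and by $(*)$ there are at most two such intervals. Hence we can color the intervals greedily with three colors so that each color class is laminar.

Fix a color class and consider its inclusion forest. Each interval begins and ends at the same node, so deleting its arcs from an enclosing tour leaves a tour. Let $c(I)$ be the length of the arcs of $I$ that lie in no child of $I$. These values sum to at most $d(Y)$. By $(*)$, $W_I$ uses no position of a grandchild of $I$. It is therefore a shortcut of the tour obtained from $I$ by deleting its grandchildren, and
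\[
d(W_I)\le c(I)+\sum_{I'\text{ child of }I}c(I').
\]
Each of the three classes thus contributes at most $2d(Y)$.
\end{proof}

\subsection{Connecting the cycles}

\begin{proofof}{Theorem \ref{thm:round}}
For each level $i$ and each of its cores $M$, choose $4^i/8$ segments that meet $M$. In each of them, splice a copy of $C_M$ into $Z$ at a visit to $M$, and mark one visit to each node of $M$ on that copy. The resulting tour $Y$ satisfies the hypothesis of Lemma \ref{lem:ranked}, and $d(Y)\le(1+\frac32\rho)d(G)$ by Lemma \ref{lem:core}.

Take the tours of Lemma \ref{lem:ranked} with weight $1/N$ each, and those of Lemma \ref{lem:noncore} with their weights divided by $N$. We call all these tours \emph{detours}. Their total weighted length is at most
\[
\bigl(7(1+\tfrac32\rho)+2\rho\bigr)\,d(G)/N\le200\,d(G)/N.
\]
Set $\theta_r=1$. For another node $v$, of level $i$, set $\theta_v=4^i/(32N)$ if $v$ lies in a core, and $\theta_v=4^i/(64N)$ otherwise. Then $\theta_v\ge\lambda_v/(256N)$. The \emph{representative} of a detour is a node $u$ on it with largest $\theta_u$. The detour \emph{serves} those of its nodes $v$ that have $\theta_v\le\theta_u/2$. By the two lemmas, every $v\neq r$ is served by detours of total weight at least $2\theta_v$.

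Start with the trivial tour at $r$, and process the detours in nonincreasing order of the $\theta$-values of their representatives. Let $p_v$ be the probability that the current random tour contains $v$. For $v\ne r$ we maintain
\begin{equation}\label{eq:inv}
p_v\ \ge\ \min\bigl\{\theta_v,\ \tfrac12\cdot(\text{weight of the processed detours that serve }v)\bigr\}.
\end{equation}
Consider a detour $C$ with weight $w$ and representative $u$. All detours serving $u$ have been processed, so $p_u\ge\theta_u$. If the random tour contains $u$, splice $C$ in with probability $\min\{1,w/p_u\}$. The expected length grows by at most $w\,d(C)$. Suppose that $C$ serves $v$ and $p_v<\theta_v$. If $w\ge p_u$, then $p_v$ becomes at least $p_u\ge\theta_v$. Otherwise it grows by at least $(w/p_u)(p_u-p_v)\ge w/2$. So (\ref{eq:inv}) is preserved, and at the end $p_v\ge\theta_v$ for all $v$.

To keep the distribution small, we shortcut repeated nodes after each step. We then choose new probabilities on the current support, as a basic solution that minimizes the expected length subject to (\ref{eq:inv}). This leaves at most $n$ tours, with probabilities of polynomial encoding length.
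\end{proofof}

\section{Algorithm for directed $k$-tour}\label{sec:tour}

Let $r$ be the root, let $k\ge2$, and let $B$ be the optimal length. By trying $n$ thresholds, we may assume that exactly the nodes with $d(r,v)+d(v,r)\le B$ have been kept. The following relaxation has value at most $B$, and can be solved with a minimum cut separation routine.
\begin{align}
\min~~&d(x)\label{lp:tour}\\
\text{s.t.}~~&x(\delta^+(v))=x(\delta^-(v))&&\forall v\in V\notag\\
&x(\delta^-(S))\ge y_v&&\forall S\subseteq V\setminus\{r\},\ v\in S\notag\\
&\textstyle\sum_{v\ne r}y_v\ge k-1,\qquad 0\le x,y\le1.\notag
\end{align}

\begin{lemma}\label{lem:exact}
Given an optimal solution $(x,y)$ of LP (\ref{lp:tour}), one can compute a distribution on tours through $r$ that visits each $v$ with probability at least $y_v$ and has expected length at most $E=205000\,B$.
\end{lemma}
\begin{proof}
Let $N=2n^3$. By flow integrality, we can find an integer circulation $G$ between $\lfloor Nx\rfloor$ and $\lceil Nx\rceil$ with $d(G)\le Nd(x)$. If $y_v\ge1/n$, then the connectivity from $r$ to $v$ in $G$ is at least $Ny_v-n^2\ge Ny_v/2$. So Theorem \ref{thm:round} gives a random tour that visits $v$ with probability at least $y_v/512$. Concatenate $1024$ independent samples, which keeps the support polynomial. A node with $1/n\le y_v\le1/2$ is now visited with probability at least $1-e^{-2y_v}\ge y_v$.

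By Theorem \ref{thm:split}, the subtour LP on $r$ and the nodes with $y_v>1/2$ has value at most $2d(x)$. We always add a tour of length at most $2\rho B$ through these nodes. Finally, with probability $1/n$ we add round trips from $r$ to all nodes with $y_v<1/n$. The expected length is at most $(1024\cdot200+2\rho+1)B$.
\end{proof}

The last step is the interpolation used for the $k$-MST problem; see \cite{CRW}.

\begin{proofof}{Theorem \ref{thm:tour}}
The random tour of Lemma \ref{lem:exact} has at least $k$ distinct nodes in expectation. Passing to a basic solution, we may assume that its support has at most two tours. If each has at least $k$ nodes, return the shortest.

Otherwise the tours $C_1,C_2$ have $k_1<k\le k_2$ nodes, and $C_2$ has probability $\beta\ge(k-k_1)/(k_2-k_1)$. If $\beta\ge1/2$, return $C_2$, whose length is at most $2E$. If not, then $d(C_1)\le2E$. Shortcut $C_2$ to a cycle on its nodes outside $C_1$, of which there are at least $k_2-k_1$. By averaging, some $k-k_1$ consecutive nodes of this cycle form a path of length at most $\beta\,d(C_2)\le E$. Join its ends to $r$ and append it to $C_1$. The result has $k$ nodes and length at most $3E+2B\le10^6B$.
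\end{proofof}

\section{Algorithms for $k$-stroll and minimum-norm latency}\label{sec:apps}

By Theorems \ref{thm:red} and \ref{thm:tour}, there is an absolute constant $c$ such that Algorithm \ref{alg:plan} finds a $c$-paced walk whenever a $1$-paced walk exists. By Lemma \ref{lem:sound}, any walk that it returns is $c$-paced.

\begin{proofof}{Theorem \ref{thm:stroll}}
Run the algorithm with $T_1=\dots=T_k=B$ for $B=0,1,2,4,\dots$, and stop at the first success. This happens with $B$ at most twice the optimum, so the ratio is at most $2c$.
\end{proofof}

For norms we guess the optimal latencies at geometrically spaced ranks, as in \cite{CS}. Let $\mathrm{top}_m(x)$ be the sum of the $m$ largest entries of a nonnegative vector $x$. By Fan's dominance theorem \cite{Bhatia}, if $\mathrm{top}_m(x)\le\mathrm{top}_m(x')$ for all $m$, then $\|x\|\le\|x'\|$ in every monotone symmetric norm.

\begin{proofof}{Theorem \ref{thm:norm}}
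Consider any Hamiltonian path from $s$, with latencies $L_1\ge\dots\ge L_n$. If $L_1=0$, let $T=0$. Otherwise let $M$ be the power of two with $L_1\le M<2L_1$. For $2^j\le m<2^{j+1}$, let $T_{n+1-m}$ be the least power of two, with possibly negative exponent, that is at least $\max\{L_{2^j},M/n\}$. The path is $1$-paced for $T$ and its own endpoint. Moreover $T_{n+1-m}\le2L_{\lceil m/2\rceil}+2M/n$, so for all $m$,
\[
\mathrm{top}_m(T)\le4\,\mathrm{top}_m(L)+2M\le8\,\mathrm{top}_m(L).
\]
A $c$-paced walk, shortcut to its first visits, therefore has latency norm at most $8c\|L\|$.

Given $M$, the vector $T$ is determined by a monotone sequence of $\lfloor\log_2n\rfloor+1$ powers of two in $[M/n,M]$. There are at most $4n^2$ such sequences, and polynomially many choices of $M$. We run the algorithm with $k=n$ for every such $T$ and every endpoint, and list the paths found.
\end{proofof}

\subsection{Extensions}

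The guarantee of Theorem \ref{thm:stroll} also holds for the excess objective of \cite{Blum}. The distances $d(s,u)+d(u,v)-d(s,v)$ form an asymmetric metric in which every $s$-$t$ walk is shorter by exactly $d(s,t)$. Running the algorithm in this metric gives a $k$-stroll of length at most $d(s,t)+2c\,(\mathrm{OPT}-d(s,t))$.

\end{document}
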